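# Orbital and asymptotic stability in $L^2$ of gKdV solitons and multi-solitons for every power $1<p<5$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that solitons, and ordered sums of solitons, of the generalized KdV equation are orbitally and asymptotically stable under $L^2$ perturbations, for every real power $p\in(1,5)$. The result holds for every weak solution satisfying Kato's local mass inequality, and such solutions exist globally for all $L^2$ data. Neither uniqueness nor the energy is used. Convergence holds on a half-line whose speed has the optimal order, at a rate governed by the right tail of the data.

## 1. Introduction

We consider real solutions of
$$u_t+(u_{xx}+f(u))_x=0,\qquad f(u)=|u|^{p-1}u\ \text{ or }\ |u|^p,\qquad 1<p<5.\tag{1}$$
Put $F(u)=\int_0^uf$, $e(u)=\frac12u_x^2-F(u)$, $E(u)=\int e(u)$ and $q=\min(p,2)$. The solitons are $Q_c(x-ct)$, where
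$$Q_c(y)=\Big(\tfrac{(p+1)c}{2}\operatorname{sech}^2\tfrac{(p-1)\sqrt c\,y}{2}\Big)^{\frac1{p-1}},\qquad \|Q_c\|_2=c^\alpha\|Q_1\|_2,\qquad \alpha=\frac{5-p}{4(p-1)}.$$
In particular $m(c)=\frac12\|Q_c\|_2^2$ satisfies $m'(c)>0$.

### 1.1 Known results

**In the energy space.** Orbital stability of one soliton in $H^1$ is classical; see [We]. Asymptotic stability in weighted spaces is due to Pego–Weinstein [PW] and Mizumachi [Mi]. Martel and Merle proved it in $H^1$ for $p=2,3,4$ [MM1, MM2], and for general sufficiently smooth $f$ [MM3]. Martel–Merle–Tsai [MMT] treated sums of solitons. For $p=2,3,4$, the phase shift converges if $\int_0^\infty x^2u_0^2<\infty$ [MM4].

Cuccagna and Maeda [CM] reached all $p\in(1,5)$. They consider a solution in $C([0,T);H^1)$ that conserves energy and starts $H^1$-close to one soliton. They prove a local $L^2_tH^1_x$ bound on the remainder and, if $T=\infty$, local $L^2$ decay and convergence of the speed. For $p<2$ this is conditional: existence of such a solution and conservation of its energy are assumed.

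**Below the energy space.** Stability is known in the integrable cases $p=2$ [MV, AMV, BK, KV] and $p=3$ [KT]. Mizumachi–Tzvetkov [MT] gave a proof without integrability for one soliton and $p=2$. For $p=3$ they need $\|v_0\|_2^3\|v_0\|_{H^1}$ small, where $v_0$ is the perturbation. For $p=4$, Koch–Marzuola [KM] treat one soliton with perturbations small in $\dot B^{-1/6}_{2,\infty}$, a space that does not contain $L^2$. I know of no earlier nonlinear $L^2$ stability theorem for any non-integrable power.

### 1.2 Solutions

A *weight* is a smooth $\psi(t,x)$ with $\psi\ge0$ and $\psi_x\ge0$, such that $\psi_t,\psi_x,\psi_{xx},\psi_{xxx}$ decay exponentially in $x$, locally uniformly in $t$. The constant $1$ is a weight.

**Definition.** A *Kato solution* on $[0,T)$ is a weakly continuous map $u:[0,T)\to L^2$ such that

- $\sup_k\int_0^t\|u\|^2_{H^1(k,k+1)}<\infty$ for all $t<T$;
- (1) holds in distributions;
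- for every weight and every $t<T$,
$$\int\psi u^2\,\Big|_0^t\le\int_0^t\!\!\int(\psi_t+\psi_{xxx})u^2-3\psi_xu_x^2+2\psi_x\big(uf(u)-F(u)\big).\tag{2}$$

It is an *energy solution* if, in addition, for all $t<T$ and all weights, $u\in L^\infty(0,t;H^1)$, $\sup_k\int_0^t\|u\|^2_{H^2(k,k+1)}<\infty$, and
$$\int\psi e(u)\Big|_0^t\le\int_0^t\Xi_\psi(u),\qquad \Xi_\psi(u)=\int(\psi_t+\psi_{xxx})e(u)+\psi_x\Big(2f'(u)u_x^2-\tfrac12f(u)^2-\tfrac32u_{xx}^2\Big).\tag{3}$$

For smooth solutions, (2) and (3) are identities. The next proposition is essentially Kato's construction [Ka].

**Proposition 1.**

(a) Every $u_0\in L^2$ is the initial value of a global Kato solution. Every $u_0\in H^1$ is the initial value of a global energy solution.

(b) Every solution in $C([0,T);H^1)$ is a Kato solution. Every solution in $C([0,T);H^3)$ is an energy solution.

(c) For $f=u^2,u^3,u^4$, the solutions given by the $L^2$ well-posedness theorems [Bo, HKV, Gr] are Kato solutions.

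### 1.3 Main result

Fix $p\in(1,5)$, $N\ge1$, speeds $0<c_1^0<\dots<c_N^0$, and signs $\iota_j=\pm1$, all equal to $+1$ if $f=|u|^p$. Fix $0<a\le(q-1)\sqrt{c_1^0}/20$.

**Theorem 2.** There are $\epsilon_0,\nu_0,C>0$ with the following property. Let $x_1^0<\dots<x_N^0=0$ and $d=\min_j(x^0_{j+1}-x^0_j)$, with $d=\infty$ if $N=1$. Suppose
$$u_0=\sum_j\iota_jQ_{c_j^0}(\cdot-x_j^0)+v_0,\qquad \epsilon:=\|v_0\|_{2}+e^{-ad}\le\epsilon_0 .$$
Then every Kato solution on $[0,T)$, $T\le\infty$, with $u(0)=u_0$ can be written as
$$u(t)=\sum_j\iota_jQ_{c_j(t)}(\cdot-x_j(t))+v(t).$$
The functions $c_j,x_j$ are locally absolutely continuous, and are $C^1$ if $u\in C([0,T);H^1)$. The following hold.

**(i) Stability.** For all $t$ and $j$,
$$\|v(t)\|_2+|c_j(t)-c_j^0|+\frac{|x_j(t)-x_j^0-c_j^0t|}{1+t}\le C\epsilon,\qquad \int_0^T\|e^{-a|x-x_j(t)|}v(t)\|_{H^1}^2\,dt\le C\epsilon^2 .$$

**(ii) Tail estimate.** If $0<\sigma\le1$, $\sigma^\alpha\ge C\epsilon$ and $r\ge0$, then
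$$\sup_t\|v(t)\|_{L^2(x>\sigma t+2r)}\le C\big(\|v_0\|_{L^2(x>r)}+\epsilon\, e^{-\nu_0\sqrt\sigma\,r/2}\big).$$

Now let $T=\infty$, and let $\beta>0$ satisfy $\beta^\alpha\ge C\epsilon$.

**(iii) Asymptotic stability.** The limits $c_j^+=\lim c_j(t)=\lim x_j(t)/t$ exist, and $\|v(t)\|_{L^2(x>\beta t)}\to0$.

**(iv) Rates.** If $\int_0^\infty x^\kappa u_0^2<\infty$ for some $\kappa>0$, then
$$\|v(t)\|_{L^2(x>\beta t)}+|c_j(t)-c_j^+|=O(t^{-\kappa/2}).$$
If $\kappa>1$, then $x_j(t)-c_j^+t$ converges.

**(v) Energy solutions.** If $u$ is an energy solution, then, with no smallness assumption on $\partial_xv_0$,
$$\sup_t\|v(t)\|_{H^1}\le C(\|v_0\|_{H^1}+\epsilon),\qquad \|v(t)\|_{H^1(x>\beta t)}\to0 .$$

**What is new.** By Proposition 1(b), the case $N=1$ contains the main theorem of [CM] and its corollary for $H^3$ solutions. Theorem 2 goes further in four ways.

- The perturbation need only be small in $L^2$. This appears to be new for every $p\ne2,3$, even for one soliton of the quartic equation.
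- There is no hypothesis of existence or of energy conservation.
- Any number of solitons is allowed, for every real $p\in(1,5)$.
- The condition $\kappa=2$ of [MM4] for convergence of the phase is lowered to $\kappa>1$.

We do not prove uniqueness of Kato solutions for general data. The theorem applies to all of them.

**The condition on $\beta$ is optimal up to the constant.** Take $u_0=Q_1+Q_s(\cdot+d)$ with $s$ small, viewed as a perturbation of $Q_1$ of size $\epsilon=s^\alpha\|Q_1\|_2$. For large $d$, the case $N=2$ shows that the small soliton persists with speed close to $s$. Hence convergence to the single large soliton fails for $\beta=s/2$.

**Method.** We combine Kato's monotonicity with exponential decay of the linearized flow, as do Mizumachi–Tzvetkov [MT]. We apply monotonicity to the remainder, as in [MM4], and cut off the remainder before using the linear flow, as in [CM].

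The new ingredient is an almost monotone functional at the $L^2$ level. It is a weighted mass plus, for each soliton, a quadratic Lyapunov form of the linearized flow applied to a compactly supported piece of the remainder. The weight is designed so that its dissipation absorbs the errors at both edges of the cutoff.

## 2. Elementary inequalities and proof of Proposition 1

Distinguishing whether $|s|^{p-1}\le\tau$, we get
$$|s|^{p+1}\le\tau s^2+\tau^{-4\alpha}s^6\qquad(\tau>0).\tag{4}$$
For bounded $\rho>0$ with $|\rho'|\lesssim\rho$, we have Merle's inequality [Me]
$$\int\rho v^6\le2\|v\|_2^4\int\Big(\rho v_x^2+\frac{\rho'^2}{\rho}v^2\Big).\tag{5}$$
Indeed, $\int\rho v^6\le\|v\|_2^2\|\sqrt\rho\,v^2\|_\infty^2$ and $\|\sqrt\rho\,v^2\|_\infty\le\frac12\int|(\sqrt\rho\,v^2)'|$; now apply Cauchy–Schwarz.

Let $Z(S,v)=f(S+v)-f(S)-f'(S)v$. Then $|Z|\lesssim|S|^{p-2}v^2$ if $|v|<|S|/2$, and $|Z|\lesssim|v|^p$ otherwise. So for bounded $S$,
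$$|Z|\lesssim|v|^q+v^6,\qquad |SZ|\lesssim|S|^{q-1}(v^2+v^6).\tag{6}$$
Also, $f'$ is $(q-1)$-Hölder on bounded sets.

For $c\in[c_1^0/2,2c_N^0]$ and each fixed $k\geq 0$, we have $|\partial_y^kQ_c|\lesssim Q_c$. By the choice of $a$,
$$Q_c^{q-1}+|\partial_y^kQ_c|+|\partial_y^k\partial_cQ_c|\lesssim e^{-10a|y|}.\tag{7}$$

Throughout, $g(s)=(1+e^{-s})^{-1}$. It satisfies
$$0<g'\le g\le\min(1,e^s),\qquad |g''|,|g'''|\le g',\qquad g'\simeq e^{-|s|}.$$

**Proof of Proposition 1.** (a) Let $\chi_0\in C_c^\infty(-2,2)$ satisfy $0\le\chi_0\le1$ and equal $1$ on $[-1,1]$. Put $f_n(s)=f(s)\chi_0(s/n)(1-\chi_0(ns))$. Then $f_n\in C_c^\infty$, $|f_n'(s)|\lesssim|s|^{p-1}$, and $f_n\to f$ in $C^1_{loc}$.

Take data in $C_c^\infty$ converging to $u_0$ in $L^2$. By [Ka], the equation with nonlinearity $f_n$ has a global solution $u_n$, continuous in every $H^k$. It conserves mass and energy, and satisfies (2) and (3), written for $f_n$, with equality.

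Use (2) with $\psi=g(x-k)$, and absorb the nonlinear term by (4), with $\tau$ large, and (5). This bounds $u_n$ in $L^2(0,t;H^1(k,k+1))$ and in $L^6((0,t)\times(k,k+1))$, uniformly in $n$ and $k$. Hence $\partial_tu_n$ is bounded in $L^{6/5}(0,t;H^{-3}_{loc})$.

By the Arzelà–Ascoli and Aubin–Lions theorems, a subsequence converges in $C([0,t];L^2_{weak})$ for every $t$, and strongly in $L^2_{loc}$ of space-time. Since $p+1<6$, it also converges in $L^{p+1}_{loc}$. We can therefore pass to the limit in (1) and (2). Spatial tails are controlled by the uniformity in $k$, and $\iint\psi_xu_x^2$ is weakly lower semicontinuous.

If $u_0\in H^1$, let the data converge in $H^1$. The conservation laws, (4) and (5) bound $u_n$ in $L^\infty_tH^1$. Then (3) with $\psi=g(x-k)$ bounds $u_n$ in $L^2(0,t;H^2(k,k+1))$, uniformly in $k$. So $u_n\to u$ locally uniformly and in $L^2(0,t;H^1_{loc})$.

The mass identity with $\psi=1-\chi_0(x/R)$ gives
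$$\int_{|x|>2R}u_n(t)^2\le\int_{|x|>R}u_n(0)^2+Ct/R\qquad(R\ge1).$$
Thus $u_n(t)\to u(t)$ in $L^2\cap L^{p+1}$, and (3) follows by lower semicontinuity.

(b) If $u\in C_tH^1$, then $u_t+u_{xxx}=-f(u)_x\in C_tL^2$. Mollify in $x$, multiply by $\psi$ times the mollified solution, integrate by parts, and remove the mollifier. This gives (2) with equality. If $u\in C_tH^3$, then $u\in C^1_tL^2$ and $u_{xx}+f(u)\in C_tH^1$, which justifies the integrations by parts leading to (3).

(c) These solutions are limits in $C_tL^2$ of smooth solutions, so the argument of (a) applies. ∎

## 3. A Lyapunov form for the linearized flow

Fix $c\in\{c_1^0,\dots,c_N^0\}$ and write
$$Q=Q_c,\qquad V=pQ^{p-1},\qquad L=-\partial_y^2+c-V,\qquad \mathcal L=\partial_yL .$$
We use the following classical facts [We]. The kernel of $L$ is spanned by $Q'$, and $L\partial_cQ=-Q$. Since $p<5$, we have $\langle Lw,w\rangle\ge0$ for $w\in H^1$ orthogonal to $Q$, with equality only for multiples of $Q'$.

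Let $\|w\|_a=\|e^{ay}w\|_2$ be the norm of $L^2_a$, and let $\|w\|_{1,a}=\|e^{ay}w\|_1$. Set
$$Y_1=\int_{-\infty}^y\partial_cQ,\qquad Y_2=Q.$$
Then $Y_i\in L^2_{-a}$, $|Y_i|+|Y_i'|\lesssim e^{ay}$, $\mathcal L^*Y_1=Y_2$ and $\mathcal L^*Y_2=0$. The matrix
$$\begin{pmatrix}\int Q'Y_1&\int\partial_cQ\,Y_1\\ \int Q'Y_2&\int\partial_cQ\,Y_2\end{pmatrix}=\begin{pmatrix}-m'(c)&*\\0&m'(c)\end{pmatrix}\tag{8}$$
is invertible. Let $\Pi$ be the projection of $L^2_a$ onto $X=\{w:\int wY_1=\int wY_2=0\}$ along $\operatorname{span}(Q',\partial_cQ)$. It commutes with $\mathcal L$.

The next lemma is known. The decay is due to Pego–Weinstein [PW] under a spectral hypothesis, which follows from Martel's identity [Ma], as observed in [KM, CM]. The $L^1$ smoothing is as in [MT]. We include a proof valid for all $p$.

**Lemma 3.** $\mathcal L$ generates a $C_0$-semigroup $U(t)$ on $L^2_a$. For some $b_0>0$, all $w\in L^2_a$ and all $G_0,G_1\in C_c^\infty$,
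$$\|U(t)\Pi w\|_a\lesssim e^{-b_0t}\|w\|_a,\qquad\|U(t)\Pi(G_0+G_1')\|_a\lesssim(1+t^{-3/4})(\|G_0\|_{1,a}+\|G_1\|_{1,a}).\tag{9}$$

*Proof.* Let $\mathcal L_0=-\partial^3+c\partial$. After conjugation by $e^{ay}$, its symbol has real part $-3a\xi^2-a(c-a^2)$. So $e^{t\mathcal L_0}$ decays exponentially, and for $t\le1$ and $k=0,1$,
$$\|\partial^ke^{t\mathcal L_0}w\|_a\lesssim\min\big(t^{-1/2}\|w\|_a,\ t^{-3/4}\|w\|_{1,a}\big).$$
By the Miyadera–Voigt theorem [EN, §III.3], $\mathcal L$ with domain $e^{-ay}H^3$ generates a semigroup, and
$$U(t)=e^{t\mathcal L_0}-\int_0^te^{(t-s)\mathcal L_0}\partial V\,U(s)\,ds.$$
The singular Gronwall inequality gives the second bound in (9) for $t\le1$. For $t\ge1$ it then follows from the first.

Each operator $e^{\tau\mathcal L_0}\partial V$, $\tau>0$, is compact, so $U(t)-e^{t\mathcal L_0}$ is compact. Thus $U$ is quasi-compact. By [EN, §V.3], the first bound follows once we show that
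$$\mathcal Lw=\lambda w,\quad w\in X,\quad\operatorname{Re}\lambda\ge0\quad\Longrightarrow\quad w=0.$$

*Decay of $w$.* We have $w=-(\lambda-\mathcal L_0)^{-1}(Vw)'$, and $(Vw)'$ decays exponentially at both ends. The polynomial $\varrho^3-c\varrho+\lambda$ has no root with $-\sqrt c<\operatorname{Re}\varrho<0$. It has an imaginary root only if $\lambda=ik(k^2+c)$ with $k\in\mathbb R$, and that root is then the simple root $ik$.

Computing the resolvent kernel by residues, we see that $w,w',w''$ decay exponentially at both ends, except possibly for a term $w_-e^{iky}$ in $w$ at $-\infty$ when $\lambda$ is imaginary.

Put $z=Lw$, so that $z'=\lambda w$. For imaginary $\lambda$, the quantity $\frac12|z|^2+\operatorname{Re}(\lambda w\bar w')$ has zero derivative. Its limit at $+\infty$ is $0$, and its limit at $-\infty$ is $\frac12(k^2+c)(3k^2+c)|w_-|^2$. Hence $w_-=0$.

*The case $\operatorname{Re}\lambda>0$.* Here $\operatorname{Re}\lambda\,\langle Lw,w\rangle=\operatorname{Re}\int z'\bar z=0$. Since $w\perp Q$, we get $w\in\mathbb CQ'$.

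*The case $\operatorname{Re}\lambda=0$.* Write $z=\varphi Q$. Use $Lz'=\lambda z$ and $L(\varphi Q')=-\varphi''Q'-2\varphi'Q''$ to obtain Martel's identity
$$0=\operatorname{Re}\int z'\,\overline{L(\varphi Q')}=\frac32\int|\varphi'|^2(Q'^2-QQ'')=\frac{3(p-1)}{2(p+1)}\int|\varphi'|^2Q^{p+1}.$$
The boundary terms vanish because $z$ and its derivatives decay. Thus $Lw\in\mathbb CQ$.

In both cases $w\in\operatorname{span}(Q',\partial_cQ)$, so $w=\Pi w=0$. ∎

Define
$$\mathcal B(w)=\int_0^\infty\|U(t)\Pi w\|_a^2\,dt,\qquad\text{so that}\quad 0\le\mathcal B(w)\lesssim\|w\|_a^2 .$$

**Lemma 4.** Let $w(t)\in X$ be weakly continuous in $L^2$, and suppose $w_t=\mathcal Lw+G_0+\partial_yG_1$ in distributions, with $G_i\in L^1_{t,y}$. Suppose $w,G_0,G_1$ are supported in a fixed bounded $y$-interval. Then $\mathcal B(w(t))$ is absolutely continuous and
$$\Big|\frac d{dt}\mathcal B(w)+\|w\|_a^2\Big|\le C\|w\|_a(\|G_0\|_{1,a}+\|G_1\|_{1,a}),$$
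with $C$ independent of the interval.

*Proof.* For smooth compactly supported functions, the associated bilinear form satisfies $2\mathcal B(w,\mathcal Lw)=-\|\Pi w\|_a^2$. By (9), it also satisfies
$$|\mathcal B(w,G_0+G_1')|\lesssim\|w\|_a(\|G_0\|_{1,a}+\|G_1\|_{1,a}).$$
The spatial mollification $w^\delta$ solves the same equation with sources $G_0^\delta$ and $G_1^\delta+Vw^\delta-(Vw)^\delta$. These converge to $G_0$ and $G_1$ in $L^1_{t,y}$. Integrate $\frac d{dt}\mathcal B(w^\delta)$ over an arbitrary time interval and let $\delta\to0$. ∎

## 4. One soliton in a bounded window

We shall choose first $B$ large, then $\eta$ small, then $\epsilon_0$ small. In Sections 4 and 5, constants denoted by $C$ or $\lesssim$ are independent of these three parameters. Constants denoted by $C_B$ or $\lesssim_B$ may depend on $B$.

Let $0\le\chi\le1$ be smooth, equal to $1$ on $[-B,B]$ and supported in $I=[-B-1,B+1]$, with derivatives bounded independently of $B$.

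Fix $j$, and take the objects of Section 3 at the fixed speed $c_j^0$. Let $u$ be a Kato solution and let $x_j,c_j$ be absolutely continuous. Dropping most indices, put
$$R=\iota_jQ_{c_j(t)},\qquad z(t,y)=u(t,y+x_j(t))-R(y),\qquad w=\chi z .$$
We impose the orthogonality conditions
$$\int\chi zY_1=\int\chi zY_2=0.\tag{10}$$
Define
$$n^2=\int e^{-2a|y|}z^2,\qquad h^2=\int e^{-2a|y|}(z^2+z_y^2),\qquad\Gamma^2=\int_{B\le|y|\le B+1}e^{2ay}(z^2+z_y^2),$$
$$b=|\dot c_j|+|\dot x_j-c_j|,\qquad \mu=m(c_j)+\int Rz .$$

**Lemma 5.** Suppose (10) holds, $|c_j-c_j^0|\le\eta$ and $n\le2\eta$ on a time interval. Then, almost everywhere on it,
$$b\le C\Gamma+C_B(\eta^{q-1}n+h^2),\qquad\text{hence}\quad b\lesssim_Bh+h^2,\quad bn\lesssim_Bh^2,\tag{11}$$
$$\frac d{dt}\mathcal B(w)\le-\frac12\|w\|_a^2+C\Gamma^2+C_B\eta^{q-1}h^2,\tag{12}$$
$$|\dot\mu|\lesssim_Bh^2.\tag{13}$$

*Proof.* We have $z_t=\mathcal Lz+P_y-M$, where
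$$M=\dot c_j\,\partial_cR-(\dot x_j-c_j)R',\qquad P=(\dot x_j-c_j^0)z-(f'(R)-V)z-Z(R,z).$$
Hence $w_t=\mathcal Lw+G_0+\partial_yG_1-\chi M$, with
$$G_0=\big(\chi'''-\chi'(c_j^0-V)\big)z-\chi'P,\qquad G_1=3\chi'z_y+\chi P .$$

Applying (5) with $\rho=1$ to $e^{-a|y|}z$ gives $\int e^{-6a|y|}z^6\lesssim n^4h^2$. By (6),
$$\|P\|_{L^1(I)}\lesssim_B(b+\eta)n+n^q+n^4h^2.$$
Therefore
$$s:=\|G_0\|_{1,a}+\|G_1\|_{1,a}\le C\Gamma+C_B(\eta b+\eta^{q-1}n+h^2).$$

Pair the equation for $w$ with $Y_i$. By (10) we get $|\int\chi MY_i|\lesssim s$. For large $B$ and small $\eta$, the matrix of this system for $(\dot x_j-c_j,\dot c_j)$ is close to (8), up to signs. So $b\lesssim s$, and absorbing $C_B\eta b$ gives (11).

Lemma 4 gives $\frac d{dt}\mathcal B(w)\le-\|w\|_a^2+C\|w\|_a(s+b)$. Since $\|w\|_a\lesssim_Bn\le2\eta$, this yields (12).

Finally, using $R'''=c_jR'-f'(R)R'$, we compute
$$\dot\mu=\int Mz+\int R'Z(R,z).$$
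By (6) and (7), $|\dot\mu|\lesssim bn+n^2+n^4h^2$, which gives (13). ∎

## 5. The almost monotone functional

Let $\gamma=\frac14\min(1,c_1^0,c_2^0-c_1^0,\dots,c_N^0-c_{N-1}^0)$ and take $\eta\le\gamma$. Put
$$R_j=\iota_jQ_{c_j}(\cdot-x_j),\qquad S=\sum_jR_j,\qquad v=u-S.$$
The quantities of Section 4 now carry the index $j$.

In this section we assume that on $[0,T')$ the parameters are locally absolutely continuous, that (10) holds for each $j$, and that
$$\|v\|_2\le\eta,\qquad|c_j-c_j^0|\le\eta,\qquad|x_j-x_j^0-c_j^0t|\le1+\gamma t.\tag{14}$$
Then $x_{j+1}-x_j\ge\ell(t):=d-2+2\gamma t$. Set $\zeta=e^{-2a\ell}$, so that $\zeta\lesssim\epsilon^2e^{-4a\gamma t}$.

The difference $\Delta_j=z_j-v(\cdot+x_j)$ is the translated sum of the other solitons. By (7),
$$\int e^{-2a|y|}\big(|\Delta_j|+\Delta_j^2+\Delta_j'^2\big)\lesssim\zeta.\tag{15}$$
In particular $n_j\le2\eta$ for small $\epsilon_0$, so Lemma 5 applies.

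Let
$$\Sigma=\sum_j|R_j|,\qquad J=\sum_{j<k}|R_jR_k|^{1/2},\qquad H=f(S)-\sum_jf(R_j).$$
Then $|S_x|\lesssim\Sigma\le|S|+2J$ and $|H|\lesssim J\lesssim\Sigma$. Moreover $H_x=\sum_j(f'(S)-f'(R_j))R_j'$. Hence
$$J+|H|+|H_x|\lesssim J+\sum_{j\ne k}|R_j||R_k|^{q-1}\lesssim\zeta\sum_je^{-3a|x-x_j|}.\tag{16}$$

Set $\nu_0=\min\{a,\frac12,\frac1{B+1},\frac{a\gamma}{c_N^0+\gamma}\}$. For $\sigma\in(0,1]$ and $r\in\mathbb R$, define
$$\nu=\nu_0\sqrt\sigma,\qquad\omega(t,x)=g\big(\nu(x-\sigma t-r)\big).$$

**Proposition 6.** One can fix $B$, $\eta$ and $\epsilon_0$ so that, under the assumptions above and the condition $\sup_t\|v\|_2\le\eta\sigma^\alpha$,
$$\begin{aligned}\sup_{t<T'}\int\omega v^2&+\int_0^{T'}\Big[\sum_j\omega(t,x_j)h_j^2+\int\omega_x(\sigma v^2+v_x^2)\Big]dt\\&\lesssim_B\int\omega(0,x)v(0,x)^2dx+\epsilon^2\min(1,e^{-\nu r}),\end{aligned}\tag{17}$$
uniformly in $\sigma$, $r$ and $T'$.

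*Proof.* **Step 1: the weight.** Define
$$\phi(y)=g(ay)+e^{4aB}g\big(4a(y-B)\big),\qquad\Lambda=1+e^{4aB},$$
$$W=1+\sum_j\Lambda^{j-1}\phi(x-x_j),\qquad\psi=\omega W,\qquad\lambda_j=\Lambda^{j-1}\omega(t,x_j).$$
Note that $\lambda_j\le\lambda_N$, and that $\omega(t,x)/\omega(t,x_j)$ lies between $e^{-\nu|x-x_j|}$ and $e^{\nu|x-x_j|}$. Also
$$\phi\le\min(\Lambda,e^{ay}+e^{4ay}),\qquad 0<\phi'\le4a\phi,\qquad|\phi''|\le4a\phi',\qquad|\phi'''|\le16a^2\phi'.$$

For each $j$ we have $W\lesssim\Lambda^{j-1}e^{4a|x-x_j|}$. For the terms $k<j$, use $\phi\le\Lambda$. For the terms $k>j$, use $\phi(x-x_k)\le2e^{-a\ell}e^{4a|x-x_j|}$ and $\Lambda^Ne^{-a\ell}\le1$, which holds for small $\epsilon_0$. Thus, for each $j$,
$$\psi+\psi_x\lesssim\lambda_je^{5a|x-x_j|},\qquad\psi\lesssim_B\lambda_Ne^{a|x-x_j|}.\tag{18}$$

The dissipation is
$$D=\int\omega W_x(v^2+v_x^2)+\int\omega_xW(\sigma v^2+v_x^2).$$
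It is locally integrable in time. We have $\phi'\gtrsim e^{-a|y|}$ everywhere, and $\phi'\gtrsim e^{4aB}$ on $[B,B+1]$. This gives the key property of the weight:
$$e^{2ay}\lesssim e^{-aB}\phi'(y)\qquad\text{for }B\le|y|\le B+1 .$$
Using (15), $\nu\le a$ and $\nu(B+1)\le1$, we obtain
$$\sum_j\lambda_jh_j^2\lesssim D+\lambda_N\zeta,\qquad\sum_j\lambda_j\Gamma_j^2\le Ce^{-aB}D+C_B\lambda_N\zeta.\tag{19}$$
We collect harmless errors in $\mathcal E=\eta^{q-1}D+\lambda_N\zeta$.

**Step 2: Kato's inequality for $v$.** Inequality (2) holds for our $\psi$, as one sees by approximating $x_j$ in $W^{1,1}$ by smooth functions. The profile solves
$$S_t+(S_{xx}+f(S))_x=\mathcal R:=H_x+\sum_jM_j(\cdot-x_j).$$
Let $\mathfrak q(\varphi,\tilde\varphi)=\int(\psi_t+\psi_{xxx})\varphi\tilde\varphi-3\psi_x\varphi_x\tilde\varphi_x$. The function $\psi S$ is absolutely continuous in $t$, and smooth and exponentially decaying in $x$. By density it may be used as a test function in (1). We find
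$$\frac d{dt}\int\psi Su=\mathfrak q(S,u)+\int(\psi S)_xf(u)+\int\psi u\,(\mathcal R-f(S)_x),$$
$$\frac d{dt}\int\psi S^2=\mathfrak q(S,S)+2\int\psi S\,(\mathcal R-f(S)_x).$$
Combining these with (2) and $\int(\psi F(S))_x=0$ gives $\int\psi v^2\big|_0^t\le\int_0^t\mathcal K$, where
$$\mathcal K=\mathfrak q(v,v)+2\int\psi_xA-2\int\psi S_xZ(S,v)-2\int\psi v\mathcal R$$
and $A=vf(u)-F(u)+F(S)=\int_0^vsf'(S+s)\,ds$. By (6) and $|S_x|\lesssim|S|+J$,
$$|A|\lesssim\Sigma^{q-1}v^2+|v|^{p+1},\qquad|S_xZ|\lesssim\Sigma^{q-1}(v^2+v^6)+J .$$

**Step 3: estimate of $\mathcal K$.** We treat five groups of terms.

*The quadratic form.* We have
$$\psi_t=-\sigma\omega_xW-\omega\sum_j\Lambda^{j-1}\dot x_j\phi'(x-x_j),\qquad\psi_{xxx}\le\nu^2\omega_xW+31a^2\omega W_x .$$
Since $\nu^2\le\sigma/2$, $c_j\ge c_1^0/2$ and $31a^2\le c_1^0/4$,
$$\mathfrak q(v,v)\le-\gamma D+\sum_jb_jI_j,\qquad I_j=\Lambda^{j-1}\int\omega\,\phi'(x-x_j)v^2 .$$
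Now $I_j\le D$ and $I_j\lesssim_B\lambda_j\eta^2$, while $b_j\lesssim_B\eta+h_j^2/\eta$ by (11). Hence $b_jI_j\lesssim_B\eta D+\eta\lambda_jh_j^2\lesssim\mathcal E$.

*The pure power.* We use (4) and (5) twice.

- For $\rho=\omega W_x$, we have $|\rho'|\le5a\rho$. Take $\tau=\eta^{p-1}$ and use $\|v\|_2\le\eta$.
- For $\rho=\omega_xW$, we have $\rho'^2/\rho\lesssim\sigma\omega_xW+\omega W_x$. Take $\tau=\eta^{p-1}\sigma$ and use $\|v\|_2\le\eta\sigma^\alpha$.

In both cases $\tau^{-4\alpha}\|v\|_2^4\le\eta^{p-1}$. Therefore $\int\psi_x|v|^{p+1}\lesssim\eta^{p-1}D\le\mathcal E$.

*The terms localized at the solitons.* Let $k_j=\|e^{-2a|y|}z_j\|_2\le n_j$. By (7), (18), (15) and (5),
$$\int(\psi+\psi_x)\Sigma^{q-1}(v^2+v^6)\lesssim\sum_j\lambda_j\int e^{-5a|x-x_j|}(v^2+v^6)\lesssim\sum_j\lambda_jk_j^2+\lambda_N\zeta+\eta^4D .$$

*The modulation terms.* By (18), (15) and (11),
$$\int\psi|v||M_j(\cdot-x_j)|\lesssim\lambda_jb_j(k_j+\zeta)\le C\lambda_j\Gamma_jk_j+C_B\mathcal E .$$

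*The interaction terms.* By (16) and (18), $\int\psi(J+|vH_x|)\lesssim_B\lambda_N\zeta$.

Finally, $k_j^2\le\|w_j\|_a^2+e^{-2aB}h_j^2$. With (19), we conclude that
$$\mathcal K\le-\gamma D+C_1\sum_j\lambda_j\|w_j\|_a^2+Ce^{-aB}D+C_B\mathcal E,\tag{20}$$
where $C_1$ and $C$ do not depend on $B$.

**Step 4: adding the Lyapunov forms.** We have $|\dot\lambda_j|\lesssim\nu\lambda_j(1+b_j)$, and $b_j\|w_j\|_a^2\lesssim_B\eta h_j^2$ by (11). Since $\nu\le1/B$, (12) and (19) give, for large $B$,
$$\frac d{dt}\big(\lambda_j\mathcal B_j(w_j)\big)\le-\frac14\lambda_j\|w_j\|_a^2+Ce^{-aB}D+C_B\mathcal E.\tag{21}$$
Define
$$\mathcal F=\int\psi v^2+4C_1\sum_j\lambda_j\mathcal B_j(w_j).$$
The terms in $\|w_j\|_a^2$ from (20) and (21) cancel. Fix $B$ so that the total coefficient $Ce^{-aB}$ is at most $\gamma/4$. Then fix $\eta$ so that the total coefficient $C_B\eta^{q-1}$ is at most $\gamma/4$. We obtain
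$$\mathcal F(t)+\frac\gamma2\int_0^tD\le\mathcal F(0)+C_B\int_0^t\lambda_N\zeta .$$

By (14), $x_N^0=0$ and the choice of $\nu_0$, we have $\lambda_N\lesssim_B\min(1,e^{-\nu r})e^{a\gamma t}$. Hence $\lambda_N(0)\zeta(0)$ and $\int_0^{T'}\lambda_N\zeta$ are both $\lesssim_B\epsilon^2\min(1,e^{-\nu r})$.

Since $w_j$ is supported in $I$, (15) gives $\int\omega v^2\le\mathcal F\lesssim_B\int\omega v^2+\lambda_N\zeta$. Together with (19), this proves (17). ∎

From now on $B$ is fixed, and constants may depend on it.

## 6. Proof of Theorem 2 (i)–(iv)

**Modulation.** For each $j$, regard the two integrals in (10) as a function $\mathcal G(t,x_j,c_j)$. It is smooth in $(x_j,c_j)$, with jointly continuous and bounded derivatives. By (1), it is absolutely continuous in $t$, and $|\partial_t\mathcal G|$ is bounded by a locally integrable function of $t$, locally uniformly in the parameters.

For large $B$, its Jacobian in $(x_j,c_j)$ is close to (8), up to signs, whenever $n_j+|c_j-c_j^0|\le3\eta$ and $\eta$ is small. So the implicit function theorem continues any such zero uniquely, as an absolutely continuous function of $t$. This function is $C^1$ if $u\in C_tH^1$.

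At $t=0$ we have $\mathcal G(0,x_j^0,c_j^0)=O(\epsilon)$, so there is a zero within $O(\epsilon)$ of $(x_j^0,c_j^0)$. For this choice,
$$\|v(0)-v_0\|_{H^1}\lesssim\epsilon,\qquad|v(0,x)-v_0(x)|\lesssim\epsilon e^{-ax}\quad(x\ge0).\tag{22}$$

**Continuation.** Suppose that at a time $t_1<T$ condition (10) holds and
$$\|v(t_1)\|_2+|c_j(t_1)-c_j^0|+\frac{|x_j(t_1)-x_j^0-c_j^0t_1|}{1+t_1}\lesssim\epsilon.\tag{23}$$
We claim that (14) holds for a short time after $t_1$. Only the bound on $\|v\|_2$ needs an argument, because $u$ is merely weakly continuous. By (2) with $\psi=1$,
$$\|v(t)\|_2^2\le\Theta(t):=\|u_0\|_2^2-2\int u(t)S(t)+\|S(t)\|_2^2 .$$
The function $\Theta$ is continuous. Both $\|u_0\|_2^2$ and $\|S(t_1)\|_2^2$ equal $2\sum_jm(c_j^0)+O(\epsilon)$. Hence
$$\Theta(t_1)=\|u_0\|_2^2-\|S(t_1)\|_2^2-2\int v(t_1)S(t_1)=O(\epsilon).$$
The claim follows if $\epsilon_0\ll\eta^2$.

**Proof of (i).** Let $[0,T')$ be the maximal interval on which (10) and (14) hold. By the above, $T'>0$. Apply (17) with $\sigma=1$ and let $r\to-\infty$:
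$$\sup_{t<T'}\|v\|_2^2+\sum_j\int_0^{T'}h_j^2\lesssim\epsilon^2.\tag{24}$$
By (13), $\mu_j$ has total variation $O(\epsilon^2)$. Also $|\mu_j-m(c_j)|\lesssim n_j\lesssim\epsilon$. Since $m'>0$, we get $|c_j-c_j^0|\lesssim\epsilon$. By (11) and (24), $\int_0^tb_j\lesssim\epsilon(1+\sqrt t)$. Thus (23) holds at all times in $[0,T')$.

If $T'<T$, the parameters have limits at $T'$. By weak continuity and weak lower semicontinuity, (10) and (23) hold at $T'$. The continuation step then contradicts maximality. So $T'=T$, and (i) follows from (23), (24) and (15).

**Proof of (ii).** By (i), the hypothesis of Proposition 6 holds when $\sigma^\alpha\ge C\epsilon$ with $C$ large. Apply (17) with $2r$ in place of $r$. Then $\omega\ge\frac12$ on $x>\sigma t+2r$. By (22), the right side of (17) is
$$\lesssim\|v_0\|_{L^2(x>r)}^2+\epsilon^2e^{-\nu r}.\tag{25}$$
This proves (ii). After enlarging $C$ and decreasing $\epsilon_0$, the argument applies in particular to $\sigma=\gamma$ and to $\sigma=\min(\beta/2,\gamma)$.

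**Proof of (iii).** Taking $\sigma=\min(\beta/2,\gamma)$ and $r=\sigma t/2$ gives $\|v(t)\|_{L^2(x>\beta t)}\to0$.

Next take $\sigma=\gamma$ and $r=\gamma t/2$. By (14), $x_j(s)\ge3\gamma s+x_1^0-1$. So for large $t$ we have $\omega(s,x_j(s))\ge\frac12$ for all $s\ge t$. From (17), (25) and (15), for some $\theta>0$,
$$n_j(t)^2+\int_t^\infty h_j^2\lesssim\|v_0\|^2_{L^2(x>\gamma t/2)}+O(e^{-\theta t}).\tag{26}$$
Since $\mu_j$ converges and $n_j\to0$, the speed $c_j$ converges to some $c_j^+$, and
$$|c_j(t)-c_j^+|\lesssim n_j(t)+\int_t^\infty h_j^2.\tag{27}$$
Since $\int_0^tb_j=O(1+\sqrt t)$, we also have $x_j(t)/t\to c_j^+$.

**Proof of (iv).** Here $\|v_0\|_{L^2(x>r)}=O(r^{-\kappa/2})$, so the rates follow from (25)–(27).

If $\kappa>1$, then (26) gives $\int_t^{2t}h_j=O(t^{(1-\kappa)/2})$. Summing over dyadic $t$ shows that $h_j\in L^1(0,\infty)$. By (11) and (27),
$$|\dot x_j-c_j^+|\lesssim h_j+h_j^2+\int_t^\infty h_j^2,$$
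and the right side is integrable. ∎

## 7. Proof of Theorem 2 (v)

**The $H^1$ bound.** Expand $E(S+v)$, using $S_{xx}+f(S)=\sum_jc_jR_j+H$, (15), (16), (5) and (i). This gives
$$E(u)+\sum_jc_j^0\mu_j=\sum_j\big[E(Q_{c_j})+c_j^0m(c_j)\big]+\tfrac12\big(1+O(\epsilon^4)\big)\|v_x\|_2^2+O(\epsilon^2).$$
Since $\partial_cE(Q_c)=-cm'(c)$, each bracket is stationary at $c_j^0$, and so is constant up to $O(\epsilon^2)$. Each $\mu_j$ is also constant up to $O(\epsilon^2)$. By (3) with $\psi=1$, we have $E(u(t))\le E(u_0)$. With (22), this proves the bound. In particular $u$ is bounded.

**Convergence.** Fix $\sigma=\min(\beta/2,\gamma)$, and write $\Xi=\Xi_\omega$ and $\xi_j=x_j-\sigma t-r$. Constants may now depend on $u$ and $\sigma$, but not on $r$. The symbol $o(1)$ refers to $r\to+\infty$.

By (11), $\dot\xi_j\ge\gamma-Ch_j^2$. Multiplying by $e^{-\nu|\xi_j|}$ and integrating gives
$$\int_0^\infty\!\!\int\omega_x\Sigma\lesssim\sum_j\int_0^\infty e^{-\nu|\xi_j|}dt\lesssim1.\tag{28}$$

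In $\Xi(u)$, use $-u_{xx}^2\le-S_{xx}^2-2S_{xx}v_{xx}$ and integrate the last term by parts. Expanding the other terms and using (16), we get
$$\Xi(u)\le\sum_j\Xi(R_j)+C\zeta\sum_je^{-\nu|\xi_j|}+C\int\omega_x\Big[v^2+v_x^2+\Sigma\big(|v|^{q-1}+|v_x|\big)\Big].$$
The time integral of the second term is $o(1)$ by dominated convergence. By (17), $\iint\omega_x(v^2+v_x^2)=o(1)$. By (28) and Hölder's inequality, the time integral of the third term is then also $o(1)$.

Exact solitons satisfy (3) with equality. Therefore
$$\Xi(R_j)=(c_j-\sigma)K(c_j,\xi_j),\qquad K(c,\xi)=\int\nu g'\big(\nu(y+\xi)\big)\,e(Q_c)(y)\,dy .$$
Here $|K|+|\partial_cK|\lesssim e^{-\nu|\xi|}$ and $\int K\,d\xi=E(Q_c)$. Thus
$$\Xi(R_j)=\dot\xi_jK(c_j^+,\xi_j)+O\big((h_j+h_j^2+|c_j-c_j^+|)e^{-\nu|\xi_j|}\big).$$
The first term has time integral $E(Q_{c_j^+})+o(1)$. The second has time integral $o(1)$. This follows from (28), from $h_j\in L^2$ and $c_j\to c_j^+$, and from the fact that $e^{-\nu|\xi_j|}\to0$ uniformly on bounded time intervals.

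Since $\int\omega(0)e(u_0)=o(1)$, inequality (3) now gives
$$\limsup_{t\to\infty}\int\omega e(u)\le\sum_jE(Q_{c_j^+})+o(1).$$

On the other hand,
$$\int\omega e(u)=\int\omega e(S)-\int\big((\omega S_x)_x+\omega f(S)\big)v+\frac12\int\omega v_x^2+O\Big(\int\omega v^2\Big).$$
For fixed $r$ and $t\to\infty$, the first term tends to $\sum_jE(Q_{c_j^+})$. The second tends to $0$, by (15) and $n_j\to0$. The last is $o(1)$ uniformly in $t$, by (17). Hence $\limsup_{t\to\infty}\int\omega v_x^2=o(1)$.

For each $r$, we have $\omega\ge\frac12$ on $x>\beta t$ once $t$ is large. Letting $r\to\infty$ gives $\|v_x(t)\|_{L^2(x>\beta t)}\to0$. Together with (iii), this proves (v). ∎
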